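\documentclass{amsart}
\usepackage{geometry,amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sy}{\mathbb S}
\newcommand{\Po}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\T}{\mathcal T}
\newcommand{\hT}{{\widehat{\mathcal T}}}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Rc}{\mathcal R}
\newcommand{\B}{\mathfrak B}
\newcommand{\RM}{{\rm RM}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\inc}{\operatorname{inc}}
\newcommand{\defm}{\operatorname{def}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\trace}{\operatorname{tr}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Err}{\operatorname{Err}}
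\newcommand{\jump}[1]{[\![#1]\!]}

\begin{document}
\title[Instance optimality on Alfeld splits]{Instance optimality of adaptive methods with hybridizable stresses on tetrahedral Alfeld splits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The standard adaptive algorithm, with D\"orfler marking and newest vertex bisection, is analyzed for three-dimensional linear elasticity.  The discretization uses hybridizable symmetric stresses of any degree $k\ge1$ on Alfeld splits, including the Johnson--Mercier--K\v{r}\'{i}\v{z}ek element.  These spaces are not nested under refinement.  Linear convergence is proved for every marking parameter.  For small parameters the algorithm is shown to be instance optimal: up to a fixed factor, the total error on each computed mesh is no larger than on the best bisection mesh of proportional size.  No regularity of the solution is assumed, and the constants are uniform in the incompressible limit.  The optimality argument is general.  For the Poisson problem it gives instance optimality of D\"orfler marking and of the unmodified maximum strategy, in every dimension and polynomial degree.
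\end{abstract}

\maketitle

\section{Introduction}

Mixed methods for linear elasticity discretize the last two spaces of the complex
\begin{equation}\label{eq:complex}
\RM\xrightarrow{\subset}H^1(\Omega;\R^3)\xrightarrow{\defm}H(\inc,\Omega;\Sy)
\xrightarrow{\inc}H(\div,\Omega;\Sy)\xrightarrow{\div}L^2(\Omega;\R^3)\to0 .
\end{equation}
Here $\RM$ denotes the rigid motions, $\Sy$ the symmetric matrices, $\defm$ the symmetric gradient, and $\inc\gamma=\curl(\curl\gamma)^{\intercal}$.  Guzm\'an and Huang \cite{GH} constructed finite element subcomplexes of \eqref{eq:complex} on Alfeld splits that end in the hybridizable stress spaces of \cite{CH}.  The lowest-order member is the Johnson--Mercier--K\v{r}\'{i}\v{z}ek element \cite{JM,Krizek,GGL}.  On a polyhedron the stress is typically singular at edges, at vertices, and where the boundary condition changes.  To benefit from these elements one therefore needs locally refined meshes, which are usually produced by the loop
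\begin{equation}\label{eq:loop}
\textsf{solve}\ \longrightarrow\ \textsf{estimate}\ \longrightarrow\ \textsf{mark}\ \longrightarrow\ \textsf{refine}.
\end{equation}
This paper asks whether the loop finds the best possible meshes.

There are two obstacles.  The first is specific to macroelements.  When a tetrahedron is bisected, the Alfeld splits of its children do not refine its own split.  Neither the stress spaces nor the displacement spaces are nested, so Galerkin orthogonality between consecutive meshes is lost.  A posteriori estimates for symmetric stresses were obtained in \cite{CHHM,CGG,LS}, and optimal adaptive rates were proved in \cite{HuMa,Li} for nested polynomial stress spaces in two dimensions.  We are not aware of such rates in three dimensions, or on Alfeld splits.

The second obstacle is common to all adaptive methods.  The established theory for D\"orfler marking \cite{Dorfler,MNS,BDD,Stevenson07,CKNS,CFPP} shows that, if the best meshes with $N$ elements give an error $O(N^{-s})$, then so do the computed meshes.  \emph{Instance optimality} is stronger.  It compares each computed mesh with the best mesh of proportional size, for the given data and with constants independent of the data.  Diening, Kreuzer and Stevenson \cite{DKS} proved it for the two-dimensional Poisson problem, using a modified maximum strategy that accumulates indicators along refinement chains.  The extensions in \cite{KS,IP} use the same type of marking and are also two-dimensional.  To our knowledge, instance optimality of \eqref{eq:loop} has not been proved in three dimensions, nor for D\"orfler marking in any dimension.

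There are three main contributions.  First, for the elements above, the loop \eqref{eq:loop} converges linearly for every D\"orfler parameter (Theorem~\ref{thm:linear}).  Second, if the parameter is below a fixed threshold, the computed meshes $\T_\ell$ satisfy
\begin{equation}\label{eq:main}
\Err(\T_\ell)\le C\min\bigl\{\Err(\T):\ \#\T-\#\T_0\le c\,(\#\T_\ell-\#\T_0)\bigr\}
\end{equation}
(Theorem~\ref{thm:main}).  The minimum runs over all conforming bisection refinements of $\T_0$, and $\Err$ is the $L^2$ error of the stress plus data oscillation.  The constants do not depend on the load or on the Lam\'e parameter $\lambda$.  The stress error on the right may even be replaced by the error of the best \emph{discontinuous} piecewise polynomial approximation of degree $k$.  Third, \eqref{eq:main} holds for Lagrange elements and the Poisson problem in every dimension and degree (Theorem~\ref{thm:poisson}).  This covers the standard algorithm of \cite{CKNS} and, with a fixed number of bisections around marked elements, the plain maximum strategy with any parameter.  All of these statements count elements and assume exact solves.  They do not bound running time, and the constants produced by the convergence proof are far from sharp.

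The proofs rest on two arguments.  For optimality, the elements marked in one step are charged to those bisections of a competing mesh that the algorithm performs during the next few steps.  Each bisection is then charged only a bounded number of times.  This was suggested by the analysis of orthogonal matching pursuit in \cite{Zhang,CDD}.  It uses finest common coarsenings, as in \cite{DKS}, and a localization of the error in the spirit of \cite{Veeser,EGSV}.  For convergence, quasi-orthogonality \cite{CFPP,Feischl} is replaced by a study of convex combinations of successive discrete stresses, a quantitative version of the device familiar from Mazur's lemma.  From \cite{GH} we use the face degrees of freedom, the divergence of the bubble space, and the two traces of $\inc$.  The estimator is of the type in \cite{CHHM}, and the displacement reconstruction follows the postprocessing approach of \cite{LS}.

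Section~\ref{sec:prelim} describes the meshes, the discretization, and the algorithm.  Section~\ref{sec:abstract} proves the abstract optimality theorems.  Section~\ref{sec:estimates} derives the error estimates on Alfeld splits, and Section~\ref{sec:convergence} proves convergence and instance optimality.  The Poisson problem is treated in the appendix.

\section{Preliminaries}\label{sec:prelim}
Let $\Omega\subset\R^d$ be a bounded connected Lipschitz polytope.  The dimension $d\ge2$ is arbitrary in Subsection~\ref{subsec:meshes}, Section~\ref{sec:abstract}, and the appendix; elsewhere $d=3$.  The $L^2(D)$ inner product and norm are $(\cdot,\cdot)_D$ and $\|\cdot\|_D$, with the subscript omitted for $D=\Omega$.  If $\phi$ is a nonnegative function of simplices and $\mathcal S$ is a set of simplices, we write
\[
\phi(\mathcal S):=\Bigl(\sum_{T\in\mathcal S}\phi(T)^2\Bigr)^{1/2}.
\]

\subsection{Bisection meshes}\label{subsec:meshes}
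Let $\T_0$ be a conforming triangulation of $\Omega$ that satisfies the initial labeling condition of \cite{Stevenson08}.  Newest vertex bisection assigns to each simplex two children of equal volume.  We write $K\preceq T$ if $K$ equals $T$ or is a descendant of $T$, and set $h_T:=|T|^{1/d}$.  Let $\TT$ be the set of conforming meshes obtained from $\T_0$ by finitely many bisections.  For $\T\in\TT$, let $\B(\T)$ be the set of simplices that were bisected to produce $\T$.  Thus
\[
\#\B(\T)=\#\T-\#\T_0,
\]
and $\hT$ refines $\T$, written $\hT\ge\T$, exactly when $\B(\hT)\supset\B(\T)$.  In that case $\T\setminus\hT\subset\B(\hT)\setminus\B(\T)$.

We use the following facts from \cite{Stevenson08}.  The simplices fall into finitely many similarity classes, and the uniform refinements of $\T_0$ are conforming.  If $\T_{j+1}$ is the coarsest mesh in $\TT$ that refines $\T_j$ and in which all elements of $\M_j\subset\T_j$ are bisected, then
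\begin{equation}\label{eq:closure}
\#\T_\ell-\#\T_0\le C_{\rm cl}\sum_{j<\ell}\#\M_j .
\end{equation}

For $\T,\T'\in\TT$, let $\T\vee\T'$ and $\T\wedge\T'$ be the partitions produced by the bisections in $\B(\T)\cup\B(\T')$ and $\B(\T)\cap\B(\T')$, respectively.  The next lemma is standard; we include a proof valid in every dimension.

\begin{lemma}\label{lem:lattice}
Both $\T\vee\T'$ and $\T\wedge\T'$ belong to $\TT$, and each of their elements belongs to $\T$ or to $\T'$.
\end{lemma}
\begin{proof}
The second assertion follows from the definitions.  For conformity it suffices to show that $K\cap K'$ is empty or a subsimplex of $K$, for any two elements $K,K'$ of the partition.

Let $K,K'\in\T\wedge\T'$ with, say, $K\in\T$.  Since $K'$ is a union of elements of $\T$, the convex set $K\cap K'$ is a union of subsimplices of $K$.  One of them contains a relative interior point of $K\cap K'$, and hence all of $K\cap K'$.

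Let $K,K'\in\T\vee\T'$ with, say, $K'\in\T'$.  Choose $L\in\T'$ containing $K$.  If nonempty, $L\cap K'$ is a subsimplex of $L$.  Its intersection with $K\subset L$, which is $K\cap K'$, is therefore empty or a subsimplex of $K$.
\end{proof}

\subsection{The elasticity problem and its discretization}
Let $\Gamma_D$ be a nonempty union of boundary faces of $\T_0$, and let $\Gamma_N$ be the rest of $\partial\Omega$.  Let $H_D^1$ be the space of fields in $H^1(\Omega;\R^3)$ that vanish on $\Gamma_D$, and set
\[
H_N:=\{\tau\in H(\div,\Omega;\Sy):(\tau,\defm v)+(\div\tau,v)=0\text{ for all }v\in H_D^1\}.
\]
We choose units in which the shear modulus is $1/2$.  For $0\le\lambda<\infty$ the compliance is
\[
A\tau:=\tau-\alpha(\trace\tau)I,\qquad \alpha:=\frac{\lambda}{3\lambda+1}\in[0,\tfrac13).
\]
The norm $\|\tau\|_A:=(A\tau,\tau)^{1/2}$ satisfies $\|\dev\tau\|\le\|\tau\|_A\le\|\tau\|$, and $\|A\tau\|\le\|\tau\|$.  Given $f\in L^2(\Omega;\R^3)$, the stress $\sigma\in H_N$ and displacement $u\in H_D^1$ solve
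\[
A\sigma=\defm u,\qquad \div\sigma=f .
\]

Fix $k\ge1$.  The Alfeld split $T^{\rm R}$ of a tetrahedron $T$ consists of the four cones from its barycenter over its faces, and $\T^{\rm R}$ is the corresponding refinement of $\T$.  Let $\Po_k^{-1}(\mathcal S)$ denote the discontinuous piecewise polynomials of degree at most $k$ on $\mathcal S$.  The local spaces are
\[
\Sigma(T):=\Po_k^{-1}(T^{\rm R};\Sy)\cap H(\div,T;\Sy),\qquad V(T):=\Po_{k-1}^{-1}(T^{\rm R};\R^3),
\]
and the global spaces are
\[
\Sigma_\T:=\Po_k^{-1}(\T^{\rm R};\Sy)\cap H_N,\qquad V_\T:=\Po_{k-1}^{-1}(\T^{\rm R};\R^3).
\]
Let $Q_\T$ be the $L^2$ projection onto $V_\T$, and put $f_\T:=Q_\T f$.  The mixed method seeks $(\sigma_\T,u_\T)\in\Sigma_\T\times V_\T$ such that
\begin{equation}\label{eq:mixed}
(A\sigma_\T,\tau)+(u_\T,\div\tau)=0\quad\forall\,\tau\in\Sigma_\T,\qquad \div\sigma_\T=f_\T .
\end{equation}
It is uniquely solvable by Lemma~\ref{lem:rightinverse} below.  Since $\sigma-\sigma_\T$ is $A$-orthogonal to the divergence-free fields in $\Sigma_\T$,
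\begin{equation}\label{eq:best}
\|\sigma-\sigma_\T\|_A=\min\{\|\sigma-\tau\|_A:\tau\in\Sigma_\T,\ \div\tau=f_\T\}.
\end{equation}

The notation $a\lesssim b$ means $a\le Cb$ with $C$ depending only on $\Omega$, $\Gamma_D$, $\T_0$, and $k$; and $a\simeq b$ means $a\lesssim b\lesssim a$.  The next lemma is \cite[Lemmas~3.8 and~4.3]{GH}; see also \cite{CH}.  The bounds follow by scaling.

\begin{lemma}\label{lem:local}
{\rm(a)} For any data $g_F\in\Po_k(F;\R^3)$ on the four faces $F$ of $T$, there is $\tau\in\Sigma(T)$ with $\tau n|_F=g_F$ and
\[
\|\tau\|_T+h_T\|\div\tau\|_T\lesssim h_T^{1/2}\sum_F\|g_F\|_F .
\]
{\rm(b)} If $g\in V(T)$ is $L^2(T)$-orthogonal to $\RM$, there is $\tau\in\Sigma(T)$ with $\tau n=0$ on $\partial T$, $\div\tau=g$, and $\|\tau\|_T\lesssim h_T\|g\|_T$.
\end{lemma}

Define $\|g\|_{-1}:=\sup_{0\ne v\in H_D^1}(g,v)/\|\defm v\|$.  Then $\|\div\tau\|_{-1}\le\|\tau\|$ for $\tau\in H_N$.  Let $h_\T$ be the function equal to $h_T$ on $T\in\T$.  The inequalities of Poincar\'e and Korn give
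\begin{equation}\label{eq:meanzero}
\|g\|_{-1}\lesssim\|h_\T g\|\qquad\text{if $g$ has zero mean on every }T\in\T.
\end{equation}
Uniformity in $\lambda$ comes from the standard estimate
\begin{equation}\label{eq:devdiv}
\|\tau\|\lesssim\|\tau\|_A+\|\div\tau\|_{-1},
\end{equation}
valid for $\tau\in H_N$ provided that $\int_\Omega\trace\tau=0$ when $\Gamma_N=\emptyset$.  To verify it, choose $v\in H_D^1$ with $\div v=\trace\tau$ and $\|v\|_{H^1}\lesssim\|\trace\tau\|$, and note that $\frac13\|\trace\tau\|^2=-(\div\tau,v)-(\dev\tau,\defm v)$.  When $\Gamma_N=\emptyset$, testing with $I$ shows that $\sigma$ and all $\sigma_\T$ have zero mean trace.  We apply \eqref{eq:devdiv} only to linear combinations of these fields.

\subsection{The estimator and the adaptive algorithm}
Let $\Pi_\T$ be the $L^2$ projection onto $\Po_k^{-1}(\T;\Sy)$, the piecewise polynomials on the \emph{unsplit} mesh.  Set
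\[
e(\tau;T):=\min_{q\in\Po_k(T;\Sy)}\|\tau-q\|_T,\qquad
\osc(T):=h_T\min_{p\in\Po_{k-1}(T;\R^3)}\|f-p\|_T .
\]
The total error and the best broken error are defined by
\begin{equation}\label{eq:errors}
\Err(\T)^2:=\|\sigma-\sigma_\T\|^2+\osc(\T)^2,\qquad
\E(\T)^2:=e(\sigma;\T)^2+\osc(\T)^2 .
\end{equation}

Let $\F$ be the set of faces of $\T$ that are interior or lie in $\Gamma_D$.  Each face has a fixed unit normal $n$, outward on $\partial\Omega$.  The jump $\jump{\cdot}$ is the value on the side that $n$ points out of, minus the value on the other side; on $\Gamma_D$ it is the trace.  Let $\Pi_F$ be the tangential projection, and let $\nabla_F$ and $\defm_F$ be the tangential gradient and symmetric gradient.  The two traces associated with $\inc$ are
\[
\tr_1\gamma:=\Pi_F\gamma\Pi_F,\qquad
\tr_2\gamma:=2\defm_F(\Pi_F\gamma n)-\Pi_F(\partial_n\gamma)\Pi_F .
\]
For smooth $w$ they satisfy \cite[Subsection~2.4]{GH}
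\begin{equation}\label{eq:traces}
\tr_1(\defm w)=\defm_F(\Pi_Fw),\qquad \tr_2(\defm w)=\nabla_F^2(w\cdot n).
\end{equation}
For $\gamma\in\Po_k^{-1}(\T;\Sy)$ and $T\in\T$, define
\[
\varrho_\T(\gamma;T)^2:=h_T^4\|\inc\gamma\|_T^2+\sum_{F\in\F,\,F\subset\partial T}
\bigl(h_T\|\jump{\tr_1\gamma}\|_F^2+h_T^3\|\jump{\tr_2\gamma}\|_F^2\bigr).
\]
Inverse estimates give
\begin{equation}\label{eq:rhostable}
\varrho_\T(\gamma;\T)\lesssim\|\gamma\| .
\end{equation}
A bisection multiplies $h_T$ by $2^{-1/3}$ and creates no new jumps of $\gamma$.  Hence, for $\hT\ge\T$,
\begin{equation}\label{eq:rhoreduce}
\varrho_\hT(\gamma;\hT)^2\le\varrho_\T(\gamma;\T)^2-(1-2^{-1/3})\,\varrho_\T(\gamma;\T\setminus\hT)^2 .
\end{equation}
The error indicators are
\begin{equation}\label{eq:eta}
\eta_\T(T)^2:=\varrho_\T(A\Pi_\T\sigma_\T;T)^2+e(\sigma_\T;T)^2+\osc(T)^2 .
\end{equation}

Fix $0<\theta\le1$ and $C_{\rm m}\ge1$.  Given $\T_j$, the algorithm solves \eqref{eq:mixed} and computes \eqref{eq:eta}.  It then selects $\M_j\subset\T_j$ such that
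\begin{equation}\label{eq:dorfler}
\eta_{\T_j}(\M_j)\ge\theta\,\eta_{\T_j}(\T_j),
\end{equation}
with $\#\M_j$ at most $C_{\rm m}$ times the least cardinality of such a set.  Finally, $\T_{j+1}$ is the coarsest conforming refinement in which all elements of $\M_j$ are bisected.  We abbreviate $\sigma_j=\sigma_{\T_j}$, $f_j=f_{\T_j}$, $\eta_j=\eta_{\T_j}$, $\E_j=\E(\T_j)$, $\B_j=\B(\T_j)$, and so on.

\section{Instance optimality of adaptive loops}\label{sec:abstract}
In this section the differential equation plays no role.  Let $\E$ be a nonnegative function of simplices such that
\begin{equation}\label{eq:subadd}
\E(T')^2+\E(T'')^2\le\E(T)^2\qquad\text{whenever $T',T''$ are the children of }T.
\end{equation}
The quantity in \eqref{eq:errors} is of this form.  By \eqref{eq:subadd}, $\E(\T)$ does not increase under refinement.  Since $\E(T)$ does not depend on the mesh containing $T$, Lemma~\ref{lem:lattice} gives
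\begin{equation}\label{eq:meet}
\E(\T\wedge\T')\le\E(\T)+\E(\T').
\end{equation}

Suppose that indicators $\eta_\T(T)$ are given for all $T\in\T\in\TT$, and that there are constants $C_1,C_2,C_3\ge1$ with the following properties.
\begin{itemize}
\item[(H1)] $\eta_\T(\T)\le C_1\E(\T)$ for all $\T\in\TT$.
\item[(H2)] For all $\hT\ge\T$ there is $\Rc\subset\T$ with $\#\Rc\le C_2\#(\T\setminus\hT)$ and
\[
\E(\T)\le C_3\bigl(\eta_\T(\Rc)+\E(\hT)\bigr).
\]
\end{itemize}
Let $\T_0\le\T_1\le\cdots$ be meshes with marked sets $\M_j$ satisfying \eqref{eq:closure}.  Put $\kappa:=1/(4C_3)$.  We call the sequence \emph{instance optimal with constant $c>0$} if, for all $\ell$ and all $\T_*\in\TT$,
\begin{equation}\label{eq:io}
\#\B(\T_*)\le c\,\#\B_\ell\quad\Longrightarrow\quad\E_\ell\le\kappa^{-1}\E(\T_*).
\end{equation}
To prove this, it suffices to find $C_4$ such that
\begin{equation}\label{eq:count}
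\E(\T_*)<\kappa\E_\ell\quad\Longrightarrow\quad\sum_{j<\ell}\#\M_j\le C_4\,\#\B(\T_*).
\end{equation}
Indeed, take $c=1/(2C_{\rm cl}C_4)$.  If \eqref{eq:io} failed, then \eqref{eq:closure} and \eqref{eq:count} would give $\#\B_\ell\le\frac12\#\B_\ell$.  This forces $\T_*=\T_\ell=\T_0$, contrary to $\E(\T_*)<\kappa\E_\ell$.

The key step is to compare $\T_j$ with the part of $\T_*$ that the algorithm itself will produce.

\begin{lemma}\label{lem:compare}
Let $i\ge j$, and suppose that $\E_i\le\kappa\E_j$ and $\E(\T_*)\le\kappa\E_j$.  Then there is $\Rc\subset\T_j$ with
\[
\E_j\le2C_3\,\eta_j(\Rc),\qquad \#\Rc\le C_2\,\#\bigl((\B_i\setminus\B_j)\cap\B(\T_*)\bigr).
\]
\end{lemma}
\begin{proof}
Set $\hT:=\T_j\vee(\T_i\wedge\T_*)$.  Then $\B(\hT)\setminus\B_j=(\B_i\setminus\B_j)\cap\B(\T_*)$.  By monotonicity and \eqref{eq:meet},
\[
\E(\hT)\le\E_i+\E(\T_*)\le2\kappa\E_j .
\]
Apply (H2) to $\hT\ge\T_j$ and use $2\kappa C_3=\frac12$.
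\end{proof}

\begin{theorem}\label{thm:abstract}
Assume {\rm(H1)}, {\rm(H2)}, and
\begin{itemize}
\item[\rm(H3)] there is $N\in\mathbb N$ such that $\E_{j+N}\le\frac12\E_j$ for all $j$.
\end{itemize}
Let each $\M_j$ satisfy \eqref{eq:dorfler} with cardinality minimal up to the factor $C_{\rm m}$.  If $\theta\le\theta_*:=1/(2C_1C_3)$, then the sequence is instance optimal, with $c$ depending only on $C_2$, $C_3$, $C_{\rm m}$, $C_{\rm cl}$, and $N$.
\end{theorem}
\begin{proof}
By (H3), there is $s$, depending only on $N$ and $\kappa$, with $\E_{j+s}\le\kappa\E_j$ for all $j$.  Suppose that $\E(\T_*)<\kappa\E_\ell$, and let $j<\ell$.  Lemma~\ref{lem:compare} applies with $i=j+s$.  By (H1), the resulting set satisfies $\eta_j(\Rc)\ge\theta_*\eta_j(\T_j)$, so it is admissible in \eqref{eq:dorfler}.  Therefore
\[
\#\M_j\le C_{\rm m}C_2\,\#\bigl((\B_{j+s}\setminus\B_j)\cap\B(\T_*)\bigr).
\]
A given simplex belongs to $\B_{j+s}\setminus\B_j$ for at most $s$ values of $j$.  Summing over $j<\ell$ proves \eqref{eq:count} with $C_4=sC_{\rm m}C_2$.
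\end{proof}

The same lemma applies to the maximum strategy.  This variant is used only in the appendix.  Write $\bar\eta_j:=\max_{T\in\T_j}\eta_j(T)$.

\begin{theorem}\label{thm:maximum}
Assume {\rm(H2)}, $\inf_{\T\in\TT}\E(\T)=0$, and
\begin{itemize}
\item[\rm(H4)] $\sum_{j\ge\ell}\eta_j(\M_j)^2\le C_5\E_\ell^2$ for all $\ell$.
\end{itemize}
Let $0<\beta\le1$, and suppose that each $\M_j$ is nonempty and $\eta_j(T)\ge\beta\bar\eta_j$ for all $T\in\M_j$.  Then the sequence is instance optimal, with $c$ depending only on $C_2$, $C_3$, $C_5$, $C_{\rm cl}$, and $\beta$.
\end{theorem}
\begin{proof}
By (H4), $\bar\eta_j\to0$.  For any $\T\in\TT$, (H2) with $\hT=\T_j\vee\T$ gives
\[
\E_j\le C_3\bigl((C_2\#\B(\T))^{1/2}\,\bar\eta_j+\E(\T)\bigr).
\]
Hence $\E_j\to0$.  Suppose that $\E(\T_*)<\kappa\E_\ell$, and define
\[
j_n:=\min\{j:\E_j\le\kappa^n\E_0\},\qquad
m_n:=\#\bigl((\B_{j_{n+2}}\setminus\B_{j_n})\cap\B(\T_*)\bigr).
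\]
Every $j<\ell$ lies in one of the intervals $[j_n,j_{n+1})$.  For such $j$ we have $\E_j>\kappa^{n+1}\E_0$, so Lemma~\ref{lem:compare} applies with $i=j_{n+2}$.  It yields $\kappa^{2n+2}\E_0^2\le4C_3^2C_2\,m_n\bar\eta_j^2$, and thus
\[
\beta^2\kappa^{2n+2}\E_0^2\,\#\M_j\le4C_3^2C_2\,m_n\,\eta_j(\M_j)^2 .
\]
Sum over the indices $j<\ell$ in $[j_n,j_{n+1})$, and use (H4) with $\E_{j_n}\le\kappa^n\E_0$.  These steps mark at most $4C_3^2C_2C_5(\beta\kappa)^{-2}m_n$ elements in total.  Since $\sum_nm_n\le2\#\B(\T_*)$, we obtain \eqref{eq:count}.
\end{proof}

\section{Error estimates on Alfeld splits}\label{sec:estimates}
This section verifies (H1) and (H2) for the mixed method and proves that $\Err(\T)\simeq\E(\T)$.  Let $\omega_T$ denote the set of elements of $\T$ that meet $T$.  For $F\in\F$, let $h_F$ be its diameter and $\Omega_F$ the union of the elements containing it.  The elementwise symmetric gradient is $\defm_\T$.

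\subsection{Reconstruction of displacements}
For $w\in\Po_{k+1}^{-1}(\T;\R^3)$, let $\tilde w\in H_D^1$ be obtained by averaging the values of $w$ at the Lagrange nodes and setting the values on $\Gamma_D$ to zero.  Since $\Omega$ is Lipschitz, the elements around a node are connected through faces, and the standard estimate \cite{KP} gives
\begin{equation}\label{eq:average}
h_T^{-2}\|w-\tilde w\|_T^2+\|\nabla(w-\tilde w)\|_T^2\lesssim\sum_{F\in\F,\,F\cap T\ne\emptyset}h_F^{-1}\|\jump w\|_F^2 .
\end{equation}

We say that $w$ is \emph{matched} to $v\in V_\T$ if $(v-Q_\T w,r)_T=0$ for all $r\in\RM$ and $T\in\T$.  Any $w$ can be matched to $v$ by adding a rigid motion on each element.  Indeed, the local projection onto $V(T)$ is injective on $\RM$, because an affine field with zero mean on the four subtetrahedra vanishes at four affinely independent points.

\begin{lemma}\label{lem:reconstruct}
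Let $\gamma\in L^2(\Omega;\Sy)$ and $v\in V_\T$ satisfy $(\gamma,\tau)+(v,\div\tau)=0$ for all $\tau\in\Sigma_\T$.  Let $w\in\Po_{k+1}^{-1}(\T;\R^3)$ be matched to $v$, and let $P_F$ be the $L^2$ projection onto $\Po_k(F;\R^3)$.  Then, for $T\in\T$ and $F\in\F$,
\[
h_T^{-1}\|v-Q_\T w\|_T\lesssim\|\gamma-\defm w\|_T,\qquad
h_F^{-1/2}\|P_F\jump w\|_F\lesssim\|\gamma-\defm_\T w\|_{\Omega_F}.
\]
\end{lemma}
\begin{proof}
Integration by parts gives, for $\tau\in\Sigma_\T$,
\[
(\gamma-\defm_\T w,\tau)+(v-Q_\T w,\div\tau)+\sum_{F\in\F}(P_F\jump w,\tau n)_F=0 .
\]
For the first bound, use Lemma~\ref{lem:local}(b) to choose $\tau$ supported in $T$ with $\div\tau=v-Q_\T w$ on $T$.  For the second, use Lemma~\ref{lem:local}(a) to choose $\tau$ supported in $\Omega_F$, with $\tau n=P_F\jump w$ on $F$ and $\tau n=0$ on all other faces of $\T$.  The divergence term is then controlled by the first bound.
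\end{proof}

We also need the following property of polynomial strains.  For each $\gamma\in\Po_k(T;\Sy)$ there is $w\in\Po_{k+1}(T;\R^3)$ with
\begin{equation}\label{eq:polystrain}
\|\gamma-\defm w\|_T\lesssim h_T^2\|\inc\gamma\|_T .
\end{equation}
This follows by scaling, because the kernel of $\inc$ in $\Po_k(T;\Sy)$ is $\defm\Po_{k+1}(T;\R^3)$.

\begin{lemma}\label{lem:displacement}
There is $\tilde u_\T\in H_D^1$ such that, for all $T\in\T$,
\[
\|A\sigma_\T-\defm\tilde u_\T\|_T+h_T^{-1}\|u_\T-Q_\T\tilde u_\T\|_T\lesssim\eta_\T(\omega_T).
\]
\end{lemma}
\begin{proof}
Put $\gamma:=A\Pi_\T\sigma_\T$.  Choose $w$ elementwise by \eqref{eq:polystrain}, and match it to $u_\T$.  Then
\[
\|\gamma-\defm w\|_T+\|A\sigma_\T-\defm w\|_T\lesssim\eta_\T(T).
\]
By \eqref{eq:mixed}, Lemma~\ref{lem:reconstruct} applies to the pair $(A\sigma_\T,u_\T)$.  It bounds $h_T^{-1}\|u_\T-Q_\T w\|_T$ and $h_F^{-1/2}\|P_F\jump w\|_F$ by the adjacent indicators.

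It remains to bound the rest of the jump.  A polynomial $p$ on $F$ with $\defm_F(\Pi_Fp)=0$ and $\nabla_F^2(p\cdot n)=0$ is affine, and so satisfies $P_Fp=p$.  Scaling and \eqref{eq:traces} therefore give
\[
h_F^{-1/2}\|\jump w-P_F\jump w\|_F\lesssim h_F^{1/2}\|\jump{\tr_1\defm_\T w}\|_F+h_F^{3/2}\|\jump{\tr_2\defm_\T w}\|_F .
\]
Replacing $\defm_\T w$ by $\gamma$ on the right costs at most $C\|\gamma-\defm_\T w\|_{\Omega_F}$, by inverse estimates.  So the right side is also bounded by the adjacent indicators.  The result follows from \eqref{eq:average} with $\tilde u_\T:=\tilde w$.
\end{proof}

\subsection{Localization of the error}

\begin{lemma}\label{lem:rightinverse}
For every $g\in V_\T$ there is $\xi\in\Sigma_\T$ with $\div\xi=g$ and $\|\xi\|\lesssim\|g\|_{-1}$.
\end{lemma}
\begin{proof}
For $v\in V_\T$, define $Gv\in\Sigma_\T$ by $(Gv,\tau)=-(v,\div\tau)$ for all $\tau\in\Sigma_\T$.  Let $w$ be the piecewise rigid motion matched to $v$.  Then $\defm_\T w=0$ and $P_F\jump w=\jump w$.  Lemma~\ref{lem:reconstruct} and \eqref{eq:average} give
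\[
\|h_\T^{-1}(v-Q_\T w)\|+\|h_\T^{-1}(w-\tilde w)\|+\|\defm\tilde w\|\lesssim\|Gv\| .
\]
Testing $g$ with bubble functions on $\T^{\rm R}$ shows that $\|h_\T g\|\lesssim\|g\|_{-1}$.  Hence
\[
|(g,v)|=|(g,v-Q_\T w)+(g,w-\tilde w)+(g,\tilde w)|\lesssim\|g\|_{-1}\|Gv\| .
\]
By the Riesz theorem there is $\xi$ in the range of $G$ with $\|\xi\|\lesssim\|g\|_{-1}$ and $(\xi,Gv)=-(g,v)$ for all $v\in V_\T$.  This says that $\div\xi=g$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $\tau\in H_N$, $g\in V_\T$, and $q\in\Po_k^{-1}(\T^{\rm R};\Sy)$.  There is $y\in\Sigma_\T$ with $\div y=g$ and
\[
\|\tau-y\|\lesssim\delta:=\|\tau-q\|+\|\div\tau-g\|_{-1}.
\]
\end{lemma}
\begin{proof}
For $v\in H_D^1$ we have
\[
|(q,\defm v)+(g,v)|=|(q-\tau,\defm v)+(g-\div\tau,v)|\le\delta\|\defm v\| .
\]
Integrate by parts on $\T^{\rm R}$, and test with element bubbles and then with face bubbles, as in \cite{Verfurth}.  This gives
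\[
\sum_Fh_F\|\jump{qn}\|_F^2\lesssim\delta^2,
\]
where the sum runs over the faces of $\T^{\rm R}$ not in $\Gamma_D$, and $\jump{qn}=qn$ on $\Gamma_N$.

On each $T\in\T$, the normal jumps across the six interior faces define a seminorm on $\Po_k^{-1}(T^{\rm R};\Sy)$ with kernel $\Sigma(T)$.  By scaling, a correction of total norm $\lesssim\delta$ therefore puts $q|_T$ in $\Sigma(T)$ for every $T$.  By inverse estimates, the jumps across the faces of $\T$ still satisfy the bound above.  Lemma~\ref{lem:local}(a) removes them.  We obtain $\tilde q\in\Sigma_\T$ with $\|\tau-\tilde q\|\lesssim\delta$.

Finally, $\|g-\div\tilde q\|_{-1}\le\|g-\div\tau\|_{-1}+\|\tau-\tilde q\|\lesssim\delta$.  Adding to $\tilde q$ the field given by Lemma~\ref{lem:rightinverse} for $g-\div\tilde q$ completes the proof.
\end{proof}

The next lemma uses ellipticity.  It shows that splitting an element improves the approximation of the exact stress by at most a constant factor, up to oscillation.

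\begin{lemma}\label{lem:unsplit}
For all $\tau\in\Po_k^{-1}(T^{\rm R};\Sy)$, we have $e(\sigma;T)\lesssim\|\sigma-\tau\|_T+\osc(T)$.
\end{lemma}
\begin{proof}
After a similarity transformation, $T$ is one of finitely many tetrahedra with $h_T=1$.  For $\alpha\in[0,\frac13]$ write $A_\alpha\tau=\tau-\alpha(\trace\tau)I$, and consider the seminorm
\[
|\tau|_\alpha:=\min_{r\in\Po_{k}(T;\Sy)}\|\inc A_\alpha\tau-r\|_{H^{-2}(T)}+\min_{p\in\Po_{k-1}(T;\R^3)}\|\div\tau-p\|_{H^{-1}(T)}
\]
on $\Po_k^{-1}(T^{\rm R};\Sy)$, with derivatives taken in the sense of distributions.  We claim that its kernel is $\Po_k(T;\Sy)$.  Polynomials clearly lie in the kernel.  Conversely, let $|\tau|_\alpha=0$ and $\gamma=A_\alpha\tau$, so that $\inc\gamma$ and $\div\tau$ are smooth.  We use the identity
\[
\inc\gamma=-\Delta\gamma+2\defm\div\gamma-\nabla^2\trace\gamma+(\Delta\trace\gamma-\div\div\gamma)I .
\]
Its trace reads $\trace\inc\gamma=(1-2\alpha)\Delta\trace\tau-\div\div\tau$, so $\trace\tau$ is smooth by elliptic regularity.  Then $\trace\gamma$ and $\div\gamma$ are smooth, and the identity shows that $\Delta\gamma$ is smooth.  Hence $\gamma$ and $\tau$ are smooth in the interior of $T$.  A smooth piecewise polynomial is a polynomial, which proves the claim.

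The seminorm is continuous in $(\alpha,\tau)$.  By compactness, $e(\tau;T)\lesssim|\tau|_\alpha$ uniformly in $\alpha\in[0,\frac13]$.  Since $\inc A\sigma=0$ and $\div\sigma=f$, we also have $|\tau|_\alpha\lesssim\|\sigma-\tau\|_T+\osc(T)$.  The triangle inequality completes the proof.
\end{proof}

\begin{theorem}\label{thm:equiv}
For all $\T\in\TT$, we have $\Err(\T)\simeq\E(\T)$.
\end{theorem}
\begin{proof}
By \eqref{eq:meanzero}, $\|f-f_\T\|_{-1}\lesssim\osc(\T)$.  Lemma~\ref{lem:approx} with $\tau=\sigma$, $g=f_\T$, and $q=\Pi_\T\sigma$, together with \eqref{eq:best}, gives $\|\sigma-\sigma_\T\|_A\lesssim\E(\T)$.  Then \eqref{eq:devdiv} gives $\Err(\T)\lesssim\E(\T)$.  The reverse bound is Lemma~\ref{lem:unsplit} with $\tau=\sigma_\T|_T$.
\end{proof}

\subsection{Bounds for the estimator}

\begin{lemma}\label{lem:efficient}
For all $\T\in\TT$, we have $\eta_\T(\T)+\|\defm(u-\tilde u_\T)\|\lesssim\E(\T)$.  In particular, {\rm(H1)} holds.
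\end{lemma}
\begin{proof}
Theorem~\ref{thm:equiv} gives $e(\sigma_\T;\T)\lesssim\E(\T)$.  It also shows that $\gamma:=A\Pi_\T\sigma_\T$ satisfies $\|\gamma-\defm u\|\lesssim\E(\T)$.

Let $b_T$ be the element bubble.  Test $\inc(\gamma-\defm u)=\inc\gamma$ with $b_T^2\inc\gamma$ to obtain
\[
h_T^2\|\inc\gamma\|_T\lesssim\|\gamma-\defm u\|_T .
\]
Choose $w$ elementwise by \eqref{eq:polystrain}.  By Korn's inequality, its rigid part can be chosen so that
\[
\|\gamma-\defm w\|_T+h_T^{-1}\|u-w\|_T+\|\nabla(u-w)\|_T\lesssim\|\gamma-\defm u\|_T .
\]
Since $\jump u=0$ on all $F\in\F$, the trace inequality gives $\sum_Fh_F^{-1}\|\jump w\|_F^2\lesssim\E(\T)^2$.  By \eqref{eq:traces} and inverse estimates on the faces, $\varrho_\T(\defm_\T w;\T)\lesssim\E(\T)$.  Applying \eqref{eq:rhostable} to $\gamma-\defm_\T w$ yields $\varrho_\T(\gamma;\T)\lesssim\E(\T)$, which proves the bound for $\eta_\T$.

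The displacement bound follows from Lemma~\ref{lem:displacement} and the identity
\begin{equation}\label{eq:rho}
\defm(u-\tilde u_\T)=A(\sigma-\sigma_\T)+\rho,\qquad \rho:=A\sigma_\T-\defm\tilde u_\T .\qedhere
\end{equation}
\end{proof}

The proof of (H2) uses that the stresses are coupled only through faces.

\begin{lemma}\label{lem:localized}
Let $\hT\ge\T$, and let $\Rc:=\bigcup_{T\in\T\setminus\hT}\omega_T$.  Then
\[
\E(\T)\lesssim\eta_\T(\Rc)+\E(\hT).
\]
Consequently, {\rm(H2)} holds and $\E(\T)\lesssim\eta_\T(\T)$.
\end{lemma}
\begin{proof}
Let $\Omega'$ be the union of the elements of $\T\setminus\hT$, and set $\tau:=\sigma_\hT-\sigma_\T$.  On each $T\in\T\cap\hT$ we have $\tau|_T\in\Sigma(T)$ and $\div\tau=0$.

Define $\tau_\T$ to be $\tau$ on these unrefined elements.  On a refined element, define $\tau_\T$ by Lemma~\ref{lem:local}(a), with normal trace $\tau n$ on the faces shared with unrefined elements and zero on the other faces.  Then $\tau_\T\in\Sigma_\T$.  The discrete trace inequality on the unrefined elements gives
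\[
\|\tau_\T\|+\|h_\T\div\tau_\T\|\lesssim\|\tau\|,
\]
and both $\tau-\tau_\T$ and $\div\tau_\T$ vanish outside $\Omega'$.  With $\rho$ as in \eqref{eq:rho}, equation \eqref{eq:mixed} gives $(\rho,\tau_\T)=(Q_\T\tilde u_\T-u_\T,\div\tau_\T)$.  By Lemma~\ref{lem:displacement} and Theorem~\ref{thm:equiv},
\[
|(\rho,\tau)|\le|(\rho,\tau-\tau_\T)_{\Omega'}|+|(Q_\T\tilde u_\T-u_\T,\div\tau_\T)_{\Omega'}|
\lesssim\eta_\T(\Rc)\,\E(\T).
\]

Now test \eqref{eq:rho} with $\sigma-\sigma_\T$:
\[
\|\sigma-\sigma_\T\|_A^2=-(f-f_\T,u-\tilde u_\T)-(\rho,\sigma-\sigma_\hT)-(\rho,\tau).
\]
Lemmas~\ref{lem:displacement} and~\ref{lem:efficient} give $\|\rho\|+\|\defm(u-\tilde u_\T)\|\lesssim\E(\T)$.  The first two terms are therefore bounded by multiples of $\osc(\T)\E(\T)$ and $\E(\hT)\E(\T)$.  Moreover, $\osc(\T)\le\eta_\T(\Rc)+\E(\hT)$.  By Theorem~\ref{thm:equiv} and \eqref{eq:devdiv},
\[
\E(\T)^2\lesssim\|\sigma-\sigma_\T\|_A^2+\osc(\T)^2\lesssim\E(\T)\bigl(\eta_\T(\Rc)+\E(\hT)\bigr).
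\]
This proves the estimate.  Shape regularity gives $\#\Rc\lesssim\#(\T\setminus\hT)$.  The last assertion follows by letting $\hT$ run through fine uniform refinements, for which $\E(\hT)\to0$.
\end{proof}

\section{Convergence and instance optimality}\label{sec:convergence}
It remains to prove (H3).  We show that every long run of the algorithm contains a shorter run on which the discrete stress hardly changes.  On that run the estimator behaves like the estimator of a fixed piecewise polynomial, and \eqref{eq:rhoreduce} can be used.

\subsection{Summability over descendants}

\begin{lemma}\label{lem:descendants}
For every tetrahedron $T$ produced by bisection and every $\tau\in\Po_k^{-1}(T^{\rm R};\Sy)$,
\[
\sum_{K\preceq T}\osc(K)^2\lesssim\osc(T)^2,\qquad \sum_{K\preceq T}e(\tau;K)^2\lesssim e(\tau;T)^2 .
\]
\end{lemma}
\begin{proof}
The descendants of generation $g$ contribute at most $2^{-2g/3}\osc(T)^2$ to the first sum.

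For the second, subtract a polynomial so that $e(\tau;T)=\|\tau\|_T$.  Then $\|\tau\|_{L^\infty(T)}^2\lesssim|T|^{-1}e(\tau;T)^2$.  We have $e(\tau;K)=0$ unless $K$ meets an interior face of $T^{\rm R}$.  The descendants of generation $g$ have diameter $\lesssim2^{-g/3}h_T$, so those that meet such a face have total volume $\lesssim2^{-g/3}|T|$.  They contribute at most $C2^{-g/3}e(\tau;T)^2$.  Summing over $g$ completes the proof.
\end{proof}

\subsection{Stabilization of the discrete stresses}
A \emph{window} is an interval of integers $J=[p,q]$; its length is $q-p$.  We set $\D_J:=\T_p\setminus\T_q$.  Since $\D_J\subset\B_q\setminus\B_p$, windows that share at most an endpoint have disjoint sets $\D_J$.  The next lemma holds for any sequence $\T_0\le\T_1\le\cdots$ in $\TT$.

\begin{lemma}\label{lem:window}
For every integer $m\ge2$ there is $N$, depending only on $m$, $\Omega$, $\Gamma_D$, $\T_0$, and $k$, with the following property.  For every $\ell$ there are a window $J\subset[\ell,\ell+N]$ of length at least $m$ and a field $\chi\in H_N$ such that
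\[
\osc(\D_J)+e(\chi;\D_J)+\max_{i\in J}\|\sigma_i-\chi\|\lesssim m^{-1/4}\E_\ell .
\]
The implied constant is independent of $m$.
\end{lemma}
\begin{proof}
If $\E_\ell=0$, take $\chi=\sigma$.  Otherwise scale the data so that $\E_\ell=1$.  By Theorem~\ref{thm:equiv}, there is $C_0\lesssim1$ with $\|\sigma-\sigma_i\|_A^2\le C_0$ for all $i\ge\ell$.  Put $r:=\lceil C_0m\rceil$ and $N:=m^{r+3}$.

\emph{Step 1: the data.}  Divide $[\ell,\ell+N]$ into $m$ consecutive windows of equal length.  Their sets $\D$ are disjoint and consist of simplices $K\preceq T$ with $T\in\T_\ell$.  By Lemma~\ref{lem:descendants}, one of these windows, $I_0=[p_0,q_0]$, satisfies
\begin{equation}\label{eq:smallosc}
\osc(\D_{I_0})\lesssim m^{-1/2}.
\end{equation}
Let $i,i'\in I_0$.  The difference $f_i-f_{i'}$ vanishes on the elements of $\T_{p_0}\cap\T_{q_0}$.  On $T\in\D_{I_0}$ it has zero mean and $h_T\|f_i-f_{i'}\|_T\le2\osc(T)$, because both local projections reproduce $\Po_{k-1}(T;\R^3)$.  By \eqref{eq:meanzero}, $\|f_i-f_{i'}\|_{-1}\lesssim m^{-1/2}$.

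For a window $I\subset I_0$, let $\mathcal C_I$ be the convex hull of $\{\sigma_i:i\in I\}$.  The last bound and \eqref{eq:devdiv} show that all $\tau,\tau'\in\mathcal C_{I_0}$ satisfy
\begin{equation}\label{eq:hull}
\|\div(\tau-\tau')\|_{-1}\lesssim m^{-1/2},\qquad \|\tau-\tau'\|\lesssim\|\tau-\tau'\|_A+m^{-1/2}.
\end{equation}

\emph{Step 2: the energy.}  Let $\chi_I$ minimize $\|\sigma-\tau\|_A$ over $\tau\in\mathcal C_I$, and put $a(I):=\|\sigma-\chi_I\|_A^2\in[0,C_0]$.  By convexity,
\begin{equation}\label{eq:convex}
\|\tau-\chi_I\|_A^2\le\|\sigma-\tau\|_A^2-a(I)\qquad\forall\,\tau\in\mathcal C_I .
\end{equation}
Start with $I=I_0$, and divide $I$ into $m$ consecutive windows $I_1,\dots,I_m$ of equal length.  If $a(I_\nu)>a(I)+1/m$ for some $\nu$, replace $I$ by $I_\nu$ and repeat.  There are at most $r$ replacements.  Since $I_0$ has length $m^{r+2}$, the process ends with windows $I_1,\dots,I_m$ of length at least $m$ such that $a(I_\nu)\le a(I)+1/m$ for all $\nu$.  By \eqref{eq:convex} and \eqref{eq:hull}, every $\chi_{I_\nu}$ is within $Cm^{-1/2}$ of $\chi_I$ in $L^2$.  Hence
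\begin{equation}\label{eq:close}
\|\chi_{I_\nu}-\chi_{I_1}\|\lesssim m^{-1/2},\qquad 1\le\nu\le m.
\end{equation}

\emph{Step 3: the refined elements.}  Let $i\in I_1$.  The sets $\D_{I_2},\dots,\D_{I_m}$ are disjoint and consist of simplices $K\preceq T$ with $T\in\T_i$.  Lemmas~\ref{lem:descendants} and~\ref{lem:efficient} give
\[
\sum_{\nu=2}^me(\sigma_i;\D_{I_\nu})^2\lesssim e(\sigma_i;\T_i)^2\lesssim1 .
\]
The left side is a convex function of the tensor field.  So the same bound holds with $\chi_{I_1}$ in place of $\sigma_i$.  Choose $\nu\ge2$ with $e(\chi_{I_1};\D_{I_\nu})\lesssim m^{-1/2}$, and set $J:=I_\nu=[p,q]$ and $\chi:=\chi_J$.  The elements of $\D_J$ do not overlap, so \eqref{eq:close} yields
\begin{equation}\label{eq:nearpoly}
e(\chi;\D_J)\lesssim m^{-1/2}.
\end{equation}
Each element of $\D_J$ lies in an element of $\D_{I_0}$.  Thus $\osc(\D_J)\lesssim m^{-1/2}$ by \eqref{eq:smallosc}.

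\emph{Step 4: the discrete stresses.}  Let $i\in J$.  An element $T\in\T_p\cap\T_q$ belongs to every mesh of the window, so $\chi|_T\in\Po_k^{-1}(T^{\rm R};\Sy)$.  On the remaining elements of $\T_p$, replace $\chi$ by $\Pi_p\chi$.  The resulting field lies in $\Po_k^{-1}(\T_i^{\rm R};\Sy)$, and by \eqref{eq:nearpoly} it is within $Cm^{-1/2}$ of $\chi$.  Also $\|\div\chi-f_i\|_{-1}\lesssim m^{-1/2}$ by \eqref{eq:hull}.  Lemma~\ref{lem:approx} provides $y\in\Sigma_{\T_i}$ with $\div y=f_i$ and $\|\chi-y\|\lesssim m^{-1/2}$.  By \eqref{eq:best},
\[
\|\sigma-\sigma_i\|_A\le\|\sigma-y\|_A\le a(J)^{1/2}+Cm^{-1/2}.
\]
Since $\sigma_i\in\mathcal C_J$, inequality \eqref{eq:convex} now gives $\|\sigma_i-\chi\|_A^2\lesssim m^{-1/2}$.  By \eqref{eq:hull}, $\|\sigma_i-\chi\|\lesssim m^{-1/4}$.
\end{proof}

\subsection{The main results}

\begin{theorem}\label{thm:linear}
Let $k\ge1$ and $0<\theta\le1$, and let the marked sets satisfy \eqref{eq:dorfler}.  Then {\rm(H3)} holds.  Consequently, there are $C>0$ and $0<\delta<1$, depending only on $\Omega$, $\Gamma_D$, $\T_0$, $k$, and $\theta$, such that
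\[
\Err(\T_{\ell+j})\le C\delta^j\Err(\T_\ell)\qquad\text{for all }\ell,j\ge0 .
\]
\end{theorem}
\begin{proof}
We may assume that $\E_\ell=1$.  Let $m\ge2$, take $N$, $J=[p,q]$, and $\chi$ from Lemma~\ref{lem:window}, and set $\gamma:=A\Pi_p\chi$.  For $i\in J$,
\[
\|\Pi_i\sigma_i-\Pi_p\chi\|\le\|\sigma_i-\chi\|+\|\Pi_i\chi-\Pi_p\chi\|
\le\|\sigma_i-\chi\|+e(\chi;\D_J)\lesssim m^{-1/4}.
\]
If $p\le i<q$, each element of $\M_i$ lies in an element of $\D_J$.  Therefore $\osc(\M_i)\le\osc(\D_J)$ and
\[
e(\sigma_i;\M_i)\le\|\sigma_i-\chi\|+e(\chi;\D_J).
\]
Together with \eqref{eq:rhostable}, these bounds give
\[
\eta_i(\M_i)\le\varrho_i(\gamma;\M_i)+Cm^{-1/4}.
\]

The field $\gamma$ does not depend on $i$.  Summing \eqref{eq:rhoreduce} over the window gives
\[
\sum_{i=p}^{q-1}\varrho_i(\gamma;\M_i)^2\lesssim\varrho_p(\gamma;\T_p)^2\lesssim\eta_p(\T_p)^2+m^{-1/2}\lesssim1 .
\]
Since $q-p\ge m$, some $i$ in this range satisfies $\eta_i(\M_i)\lesssim m^{-1/4}$.  By Lemma~\ref{lem:localized} and \eqref{eq:dorfler},
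\[
\E_{\ell+N}\le\E_i\lesssim\eta_i(\T_i)\le\theta^{-1}\eta_i(\M_i)\lesssim\theta^{-1}m^{-1/4}.
\]
For $m$ large enough this is (H3).  The last assertion follows from the monotonicity of $\E_j$ and Theorem~\ref{thm:equiv}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $k\ge1$.  There are $\theta_*>0$ and $C>0$, depending only on $\Omega$, $\Gamma_D$, $\T_0$, and $k$, with the following property.  For each $0<\theta\le\theta_*$ there is $c>0$, depending in addition only on $\theta$ and $C_{\rm m}$, such that
\[
\Err(\T_\ell)+\|u-\tilde u_{\T_\ell}\|_{H^1(\Omega)}\le C\min\{\Err(\T),\E(\T)\}
\]
for all $f\in L^2(\Omega;\R^3)$, all $0\le\lambda<\infty$, all $\ell\ge0$, and all $\T\in\TT$ with
\[
\#\T-\#\T_0\le c\,(\#\T_\ell-\#\T_0).
\]
\end{theorem}
\begin{proof}
Hypotheses (H1), (H2), and (H3) hold by Lemma~\ref{lem:efficient}, Lemma~\ref{lem:localized}, and Theorem~\ref{thm:linear}.  Theorem~\ref{thm:abstract} gives $\E_\ell\lesssim\E(\T)$.  Theorem~\ref{thm:equiv}, Lemma~\ref{lem:efficient}, and Korn's inequality complete the proof.
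\end{proof}

\appendix
\section{The Poisson problem}
Let $d\ge2$, $k\ge1$, and $f\in L^2(\Omega)$, and let $u\in H_0^1(\Omega)$ solve $-\Delta u=f$.  In this appendix $u_\T$ is the Galerkin approximation by continuous piecewise polynomials of degree $k$.  The oscillation is defined as before, and
\begin{gather*}
\eta_\T(T)^2:=h_T^2\|f+\Delta u_\T\|_T^2+h_T\|\jump{\partial_nu_\T}\|_{\partial T\cap\Omega}^2,\\
\Err(\T)^2:=\|\nabla(u-u_\T)\|^2+\osc(\T)^2,\qquad
\E(T)^2:=\min_{p\in\Po_k(T)}\|\nabla(u-p)\|_T^2+\osc(T)^2 .
\end{gather*}
Implied constants depend only on $\Omega$, $\T_0$, and $k$.

\begin{theorem}\label{thm:poisson}
There are $\theta_*>0$ and $b\in\mathbb N$, depending only on $\Omega$, $\T_0$, and $k$, such that \eqref{eq:main} holds, with constants independent of $f$, for each of the following algorithms.
\begin{itemize}
\item[\rm(a)] Mark by \eqref{eq:dorfler} with $\theta\le\theta_*$ and cardinality minimal up to $C_{\rm m}$.  Bisect the marked elements once and restore conformity.
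\item[\rm(b)] Fix any $0<\beta\le1$ and mark all $T$ with $\eta_j(T)\ge\beta\bar\eta_j$.  Apply $b$ generations of bisection to the marked elements and their face neighbors, and restore conformity.
\end{itemize}
\end{theorem}
\begin{proof}
The function $\E$ satisfies \eqref{eq:subadd}, and $\inf_\TT\E=0$.  By \cite{Veeser}, the best $H_0^1$-conforming approximation error is equivalent to the $\ell^2$ sum of the elementwise best errors.  Thus $\Err(\T)\simeq\E(\T)$.  The standard a posteriori bounds \cite{Verfurth} give $\eta_\T(\T)\simeq\Err(\T)$, and hence (H1).  The localized upper bound \cite[Lemma~3.6]{CKNS} states that
\[
\|\nabla(u_\hT-u_\T)\|\lesssim\eta_\T(\T\setminus\hT)\qquad\text{for }\hT\ge\T .
\]
Since $\osc(T)\le\eta_\T(T)$, it follows that $\Err(\T)\lesssim\eta_\T(\T\setminus\hT)+\Err(\hT)$.  This is (H2).

In case (a), \cite[Theorem~4.1]{CKNS} shows that, for a suitable fixed $\gamma>0$, the quantity $\|\nabla(u-u_j)\|^2+\gamma\,\eta_j(\T_j)^2$ contracts by a fixed factor in every step.  It is equivalent to $\E_j^2$, so (H3) holds and Theorem~\ref{thm:abstract} applies.

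In case (b), the refinement amounts to $b$ rounds of single bisections, with at most $(d+2)2^b\#\M_j$ elements marked in total.  So \eqref{eq:closure} holds with a larger constant.  We verify (H4) by a discrete lower bound, as in \cite{MNS}.

The usual proof of efficiency on $T\in\M_j$ tests the residual with functions $v$ that are products of an element or face bubble and a polynomial \cite{Verfurth}.  These functions are supported in $T$ and its face neighbors.  Let $\hat v$ be the Lagrange interpolant of $v$ on $\T_{j+1}$.  It is supported in the same elements, and
\[
\|v-\hat v\|_{L^\infty}\lesssim2^{-b/d}\|v\|_{L^\infty},\qquad \|\nabla\hat v\|_{L^\infty}\lesssim h_T^{-1}\|v\|_{L^\infty}.
\]
For $b$ large enough, $\hat v$ therefore satisfies the same upper and lower bounds as $v$, up to constants.  Since $(f,\hat v)=(\nabla u_{j+1},\nabla\hat v)$, the efficiency proof goes through with $u_{j+1}$ in place of $u$.  It gives
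\[
\eta_j(\M_j)^2\lesssim\|\nabla(u_{j+1}-u_j)\|^2+\osc(\T_j\setminus\T_{j+1})^2 .
\]
Sum over $j\ge\ell$.  By Galerkin orthogonality, the first terms add up to at most $\|\nabla(u-u_\ell)\|^2$.  The second terms add up to at most $C\osc(\T_\ell)^2$, by the argument of Lemma~\ref{lem:descendants}.  This proves (H4), and Theorem~\ref{thm:maximum} applies.
\end{proof}

\end{document}
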